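\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qal}{\mathbb{Q}^{\mathrm{al}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigTheorem}{Theorem}
\newtheorem{BigCor}[BigTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}
\begin{document}

\title[Heegner cycles at almost all ring class characters]
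{Heegner cycles and Selmer groups at almost all ring class characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cornut and Vatsal showed that Heegner points are generically nontrivial in the tower of ring class fields of $p$-power conductor. Howard and Castella--Hsieh obtained analogues for modular forms of weight $2k>2$. Here the single tower is replaced by the family of all ring class characters $\chi$, ordered by conductor. Under the Heegner hypothesis we prove that, for a set of $\chi$ of density one, the $\chi$-component of the Heegner cycle is nonzero modulo algebraic equivalence. Moreover, at a suitable prime dividing the conductor, the Bloch--Kato Selmer group of the twist by $\chi$ has dimension one and is generated by this cycle. The proof rests on congruences which exchange ramification for infinity type.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
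\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Statement of the main results}

Fix a normalized newform $f$ of weight $2k>2$ on $\Gamma_0(N)$, with $N\ge5$. Fix also a quadratic imaginary field $K$ of odd discriminant $D<-3$ in which every prime dividing $N$ splits. For $c$ prime to $ND$, write $H[c]$ for the ring class field of conductor $c$. The Kuga--Sato variety $\cV$ of dimension $2k-1$ over $X_1(N)$ carries a homologically trivial Heegner cycle $y_c\in\mathrm{CH}^k_0(\cV_{/H[c]})\otimes\Q$, recalled in \S\ref{cycles}. To a ring class character $\chi$ of conductor exactly $c$ we attach
\[
y_\chi=\sum_{\sigma\in\Gal(H[c]/K)}\chi(\sigma)\,y_c^\sigma .
\]
An embedding $\iota:\Qal\hookrightarrow\Qal_\ell$ determines Deligne's two-dimensional representation $W_{f,\iota}$ over $\Qal_\ell$ and an Abel--Jacobi map $\Psi_{f,\iota}$. By \cite{NekAJ} we obtain an element of the Bloch--Kato Selmer group
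\[
\kappa_{\chi,\iota}=\Psi_{f,\iota}(y_\chi)\in\Sel\big(K,W_{f,\iota}(k)\otimes\iota\chi\big).
\]
The functional equation of $L(f/K,\chi,s)$ has sign $-1$. Thus the smallest dimension of this group which is compatible with the Bloch--Kato conjecture is one.

The number of ring class characters whose conductor is prime to $ND$ and at most $C$ has order of magnitude $C^2$. A statement holds for \emph{almost all} $\chi$ if it fails for only $o(C^2)$ of them. Our main result, proved in \S\ref{main proof}, is the following.

\begin{BigTheorem}\label{A}
Almost every ring class character $\chi$ has the following property. Its conductor has a prime divisor split in $K$, and if $\ell$ is the largest such divisor, then there is an embedding $\iota:\Qal\hookrightarrow\Qal_\ell$ for which
\[
\kappa_{\chi,\iota}\neq0\qquad\text{and}\qquad
\Sel\big(K,W_{f,\iota}(k)\otimes\iota\chi\big)=\Qal_\ell\cdot\kappa_{\chi,\iota}.
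\]
\end{BigTheorem}

Let $\mathrm{Griff}^k(\cV)$ be the group of homologically trivial cycles of codimension $k$ on $\cV_{/\Qal}$ modulo algebraic equivalence.

\begin{BigCor}\label{B}
For almost all $\chi$ the cycle $y_\chi$ is nonzero in $\mathrm{Griff}^k(\cV)\otimes\Qal$. As $c\to\infty$ in a set of density one among the integers prime to $ND$, the cycles defined over $H[c]$ generate a subgroup of $\mathrm{Griff}^k(\cV)$ of rank at least $(1-o(1))\,[H[c]:K]$.
\end{BigCor}

For prime conductors we save a power. The characters counted in the next theorem are $\gg Q^2/\log Q$ in number.

\begin{BigTheorem}\label{C}
Among the ring class characters whose conductor is a split prime $\ell\le Q$ not dividing $N$, at most $O(Q^{3/2}\log^3Q)$ fail to have the property of Theorem \ref{A}.
\end{BigTheorem}

The proof also controls the twists of sign $+1$, in all infinity types at once.

\begin{BigTheorem}\label{D}
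For almost all $\chi$ one has $L(f/K,\chi\xi,k)\neq0$ for every unramified anticyclotomic Hecke character $\xi$ of infinity type $(j,-j)$ with $|j|\ge k$.
\end{BigTheorem}

The model for Theorem \ref{A} is Mazur's conjecture, proved by Cornut \cite{Cor} and Vatsal \cite{Vat}, in which $k=1$ and the conductor is a power of a fixed prime $p$. Howard \cite{How} showed that for $k>1$, and for $\ell$ outside a finite set containing $p$, the $\ell$-adic classes of $p$-power conductor span spaces of unbounded dimension. He also raised the problem of showing that the Selmer groups in the tower are as small as the sign allows. Castella and Hsieh \cite{CH} did this for $\ell=p$ split and ordinary. The characters in one tower form a set of density zero.

The results for varying ramification that we know of concern weight two. Michel and Venkatesh \cite{MV} obtain nonvanishing for a small power of the number of class group characters. Burungale and Tian \cite{BT} show that the number of nonvanishing characters tends to infinity with $K$. X.~Zhang \cite{XZ} proves that certain sums of Heegner points of large prime conductor have infinite order. In the cyclotomic setting there is Chinta's theorem \cite{Chi} on Dirichlet twists of prime conductor. When $k>1$, analytic estimates for $L'(f/K,\chi,k)$ do not reach Selmer groups, because the Abel--Jacobi map is not known to be injective.

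Two things are not proved here. First, the prime $\ell$ and the embedding $\iota$ in Theorem \ref{A} depend on $\chi$. The expected independence of $\ell$ of the kernel of the Abel--Jacobi map remains open. Second, we do not show that $L'(f/K,\chi,k)\ne0$. To deduce this from a Gross--Zagier formula such as \cite{Zha}, one would need the nondegeneracy of the height pairing.

We now describe the method. To an anticyclotomic character $\psi$ of infinity type $j\ge k$ is attached an algebraic number $P(f,\psi)$, a sum of Taylor coefficients of $f$ at CM points, as in \cite{RVZ,BDP}. Suppose that a prime $q$ exactly divides the conductor of $\chi$. Modulo a place above $q$, the character $\chi$ is congruent to a character $\psi'$ which is unramified at $q$ and has nonzero infinity type. By varying the place we can usually make this type small. If $q$ is split and $P(f,\psi')$ is a unit, then the Heegner class is nonzero. But $P(f,\psi')$ has small height and is defined without reference to $q$. Provided that it is nonzero, it is therefore divisible by very few primes $q$.

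To see that $P(f,\psi')$ is usually nonzero we repeat the argument, removing the large primes from the conductor one at a time. This requires a congruence at inert primes as well (\S\ref{S:local}). The small conductor which remains is treated in \S\ref{S:base}. There the role of Ratner's theorem in \cite{Cor,How} is played by several auxiliary primes and the Chebotarev theorem.

Congruences between infinity type and finite order twists go back to Kummer. They were used for Hecke characters by Rubin \cite{Rub} and Greenberg \cite{Gre}. Congruences at primes dividing the \emph{order} of the character are the basis of the nonvanishing results of \cite{FKK,KN}. At split primes our local formulas are those of Bertolini--Darmon--Prasanna \cite{BDP} and of \cite{CH}. The passage from a nonzero class to the Selmer group is the Euler system theorem of \cite{CH}.

\subsection{Notation and conventions}

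We regard $K\subset\Qal$ as subfields of $\C$. Let $\cF$ be the set of Galois conjugates of $f$. Let $H$ be the Hilbert class field of $K$ and $h=[H:K]$. All conductors are prime to $ND$. The order of conductor $c$ is $\cO_c$, and
\[
\Pic(\cO_c)=K^\times\backslash\hat K^\times/\hat\cO_c^\times
\]
is identified with $\Gal(H[c]/K)$ by the geometrically normalized reciprocity map. Fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\Z/N\Z$.

We write $\nu(\alpha)=\alpha/\bar\alpha$. For a prime $q\nmid D$ put $\epsilon_q=1$ if $q$ is split and $\epsilon_q=-1$ if $q$ is inert, and set $e_q=q-\epsilon_q$. The number of divisors of $n$ is $\mathbf d(n)$, and $\ord(\theta)$ is the order of a character $\theta$. Implied constants may depend on $f$, on $K$, and on the choices made in \S\ref{taylor}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Toric sums}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

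\subsection{Anticyclotomic characters}\label{characters}

An \emph{inertial character} is a character $\theta$ of $\hat\cO_K^\times/\hat\cO_c^\times$ for some $c$. The least such $c$ is its conductor. We write $\theta=\prod\theta_p$ for the decomposition into local components. The local factor of the group at $p^n\,\|\,c$ has order $e_pp^{n-1}$. Hence at most $c$ inertial characters have conductor $c$, and for squarefree $c$ at least $\prod_{p\mid c}(p-2)$ do. In particular the number with conductor at most $C$ is $\asymp C^2$.

\begin{Def}
For $j\in\Z$, let $X(\theta,j)$ be the set of homomorphisms $\psi:\hat K^\times\to(\Qal)^\times$ which restrict to $\theta$ on $\hat\cO_K^\times$ and to $\nu^j$ on $K^\times$. We call $j$ the \emph{type} of $\psi$.
\end{Def}

Since $\cO_K^\times=\{\pm1\}$, each $X(\theta,j)$ has $h$ elements. They are trivial on $\hat\Q^\times$, and those of type $0$ are the ring class characters. If the idele $t$ has ideal $\mathfrak t$ and $\mathfrak t^h=(\alpha)$, then
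\begin{equation}\label{values}
\psi(t)^h=\nu(\alpha)^j\cdot(\text{a value of }\theta).
\end{equation}
Thus $\psi(t)$ generates $(\mathfrak t/\bar{\mathfrak t})^j$, and all its conjugates have absolute value $1$.

\subsection{Taylor coefficients at CM points}\label{taylor}

Choose an elliptic curve $A_{/H}$ with $A(\C)\cong\C/\cO_K$. Choose a basis $\omega,\eta$ of $H^1_{\mathrm{dR}}(A/H)$ on which $\alpha\in\cO_K$ acts by $\alpha$ and $\bar\alpha$ respectively.

By a \emph{lattice} we mean a lattice $\Lambda\subset K$ whose order has conductor prime to $N$. It gives a curve $A_\Lambda=\C/\Lambda$, a quasi-isogeny $\varphi_\Lambda:A\dashrightarrow A_\Lambda$ induced by the identity of $\C$, and a point
\[
x_\Lambda=(A_\Lambda,A_\Lambda[\mathfrak N])\in Y_0(N)(\Qal).
\]
As $\mathrm{Aut}(A_\Lambda)=\{\pm1\}$, the formal neighborhood of $x_\Lambda$ is the deformation space of $A_\Lambda$. Using $\varphi_\Lambda$ and the Gauss--Manin connection, extend $\omega,\eta$ to a horizontal basis of the de Rham bundle on this neighborhood. The Hodge line is then spanned by $\omega+w_\Lambda\eta$, where $w_\Lambda$ is a local parameter at $x_\Lambda$ defined over $\Qal$.

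View $g\in\cF$ as the $k$-fold differential $g(\tau)(2\pi i\,d\tau)^k$. For $j\ge k$, and with $w=w_\Lambda$, set
\[
\Phi_j(g,\Lambda)=\Big(\frac{d}{dw}\Big)^{j-k}\Big(\frac{g}{(dw)^k}\Big)\Big|_{w=0}\in\Qal .
\]

Write $\cO_K=\Z\tau_0+\Z$ with $\mathrm{Im}\,\tau_0>0$. Let $\gamma_\Lambda\in\mathrm{GL}_2^+(\Q)$ express in terms of $(\tau_0,1)$ a basis of $\Lambda$ adapted to the level structure. Put $g_\Lambda=g|\gamma_\Lambda$, with the slash operator normalized so that scalars act trivially. Let $\partial$ be the Maass--Shimura operator.

\begin{Lem}\label{basic}
The numbers $\Phi_j$ have the following properties.
\begin{enumerate}
\item $\Phi_j(g,\alpha\Lambda)=\nu(\alpha)^{-j}\Phi_j(g,\Lambda)$ for $\alpha\in K^\times$.
\item If $\sigma\in\Gal(\Qal/H)$ acts on the torsion of $A$ by $u_\sigma\in\hat\cO_K^\times$, then $\Phi_j(g,\Lambda)^\sigma=\Phi_j(g^\sigma,u_\sigma\Lambda)$.
\item There is $\Omega_\infty\in\C^\times$ such that $\Phi_j(g,\Lambda)=\Omega_\infty^{-j}(\partial^{j-k}g_\Lambda)(\tau_0)$.
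\item For a prime $q\nmid N$, $\ \sum_{[\Lambda:\Lambda']=q}\Phi_j(g,\Lambda')=q^{1-k}a_q(g)\Phi_j(g,\Lambda)$.
\item Every conjugate of $\Phi_j(g,\Lambda)$ has absolute value at most $j!\,B_0^{\,j}$, with $B_0$ independent of $j$ and $\Lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
Multiplication by $\alpha$ identifies $x_\Lambda$ with $x_{\alpha\Lambda}$, and under this identification $w_{\alpha\Lambda}=\nu(\alpha)w_\Lambda$. This gives (a). Part (b) holds because $\sigma$ carries $(A_\Lambda,\varphi_\Lambda)$ to $(A_{u_\sigma\Lambda},\varphi_{u_\sigma\Lambda})$ and fixes $\omega,\eta$.

Over $\C$ the classes $\omega,\eta$ are multiples of $dz,d\bar z$. Hence, under $\tau\mapsto\gamma_\Lambda\tau$, the parameter $w_\Lambda$ pulls back to a multiple of $(\tau-\tau_0)/(\tau-\bar\tau_0)$, with a constant independent of $\Lambda$. Now (c) is the usual expansion of a modular form in this coordinate \cite[Proposition 17]{Zag}, and (d) follows from (c).

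The supremum of $|g_\Lambda(\tau)|(\mathrm{Im}\,\tau)^k$ is finite and independent of $\Lambda$. Cauchy's inequality on the circle $|\tau-\tau_0|=\frac12|\tau-\bar\tau_0|$ therefore gives the bound in (e) for $\Phi_j(g,\Lambda)$ itself. The same argument applies to each of the finitely many conjugates of $(g,A,\omega,\eta,\mathfrak N)$.
\end{proof}

\subsection{Denominators and size}\label{size}

Let $\theta$ have conductor $c$, let $j\ge k$, and let $\psi\in X(\theta,j)$. By Lemma \ref{basic}(a) the sum
\[
P(g,\psi)=\sum_{t\in\Pic(\cO_c)}\psi(t)\,\Phi_j(g,t\cO_c)
\]
is well defined. By Lemma \ref{basic}(b),
\begin{equation}\label{galois}
P(g,\psi)^\sigma=\theta^\sigma(u_\sigma)^{-1}P(g^\sigma,\psi^\sigma)\qquad\text{for }\sigma\in\Gal(\Qal/H).
\end{equation}

\begin{Prop}\label{height}
There is a positive integer $B$ such that, for all $g,\theta,j,\psi$ as above:
\begin{enumerate}
\item $(Bc)^jP(g,\psi)$ is an algebraic integer, all of whose conjugates have absolute value at most $(Bcj)^{2j}$;
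\item $P(g,\psi)$, the coefficients of $g$, and the values of $\psi$ lie in a number field of degree at most $Bc^3$, unramified at every prime not dividing $Bc\cdot\ord(\theta)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Call a modular form \emph{integral} if all its $\mathrm{SL}_2(\Z)$-translates have algebraic integers as Fourier coefficients. If $F$ is integral of weight $2r$, then $F^6/\Delta^r$ is integral over the ring of polynomials in the modular invariant with algebraic integer coefficients. So $F(\tau_0)/\Delta(\tau_0)^{r/6}$ is an algebraic integer.

Choose $B_1$ such that $B_1g$ is integral for all $g\in\cF$. Let $\Lambda\subset\cO_K$ have index $n$. Putting integer matrices of determinant $n$ in upper triangular form shows that $B_1n^kg_\Lambda$ is an integral form on $\Gamma(Nn)$. For $F$ of weight $2r$ we have
\[
\partial F=\Big(\frac{F'}{2\pi i}-\frac r6E_2F\Big)+\frac r6E_2^*F,\qquad
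\partial E_2^*=\frac{(E_2^*)^2-E_4}{12}.
\]
Hence $12Nn\,\partial$ preserves the ring of polynomials in $E_2^*$ whose coefficients are integral forms on $\Gamma(Nn)$. The formula of Lemma \ref{basic}(c) also applies to $\Delta$ and to $\partial\Delta=E_2^*\Delta$. It shows that $\Delta(\tau_0)^{1/6}/\Omega_\infty$ and $E_2^*(\tau_0)/\Omega_\infty$ are algebraic. We conclude that $(B_2n)^j\Phi_j(g,\Lambda)$ is an algebraic integer for a fixed $B_2$.

Fix integral ideles $t_1,\dots,t_h$ representing $\Pic(\cO_K)$. Every class in $\Pic(\cO_c)$ is represented by some $t_iu$ with $u\in\hat\cO_K^\times$. The index of $t_iu\cO_c$ in $\cO_K$ is $c$ times the norm of $t_i$, and there are at most $hc^2$ classes. Part (a) now follows from (\ref{values}) and Lemma \ref{basic}(e).

For (b), consider those $\sigma\in\Gal(\Qal/H)$ which fix $g$ and $\psi$ and satisfy $u_\sigma\in\hat\cO_c^\times$. They form a subgroup of index at most $\#\cF\cdot hc\cdot c^2$, which fixes $P(g,\psi)$ by (\ref{galois}). Once $B$ is sufficiently divisible, this subgroup contains the inertia groups above every prime $q\nmid Bc\cdot\ord(\theta)$. Indeed the values of $\psi$ are unramified at $q$ by (\ref{values}), and $A$ has good reduction above $q$.
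\end{proof}

The proposition remains true if $B$ is replaced by a multiple. We fix $B$ for the rest of the article, subject to the following further conditions.
\begin{itemize}
\item $B$ is divisible by $(2k+8)!\,N\varphi(N)Dh$, where $\varphi$ is Euler's function.
\item $A$ has good reduction over $\cO_H[1/B]$, and $\omega,\eta$ is a basis of its de Rham cohomology over that ring.
\item The image of the cyclotomic character $\Gal(\Qal/H)\to\hat\Z^\times$ contains every unit congruent to $1$ modulo $B$.
\end{itemize}

\subsection{Heegner cycles}\label{cycles}

The element $\sqrt D\in\mathrm{End}(A_\Lambda)\otimes\Q$ defines a divisor class on $A_\Lambda\times A_\Lambda$. Take the product of $k-1$ copies of it, placed in the fiber $A_\Lambda^{2k-2}$ of $\cV$ over a $\Gamma_1(N)$ structure generating $A_\Lambda[\mathfrak N]$. Sum over these structures and apply Scholl's projector. The result is the Heegner cycle $y_\Lambda$; see \cite{NekGZ}, and \cite[\S\S1--2]{How} for its Abel--Jacobi class.

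The cycle $y_c=y_{\cO_c}$ is defined over $H[c]$, and $t\in\Pic(\cO_c)$ carries it to $y_{t\cO_c}$. Thus
\[
y_\chi=\sum_{t\in\Pic(\cO_c)}\chi(t)\,y_{t\cO_c}.
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction at a prime of the conductor}\label{S:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we fix a conductor $c'$, a prime $q\nmid Bc'$, and an embedding $\iota:\Qal\hookrightarrow\Qal_q$, which we suppress from the notation. Normalize the valuation by $v(q)=1$. Congruences are taken modulo the maximal ideal. Let $W$ be the ring of Witt vectors of $\mathbb F_q^{\mathrm{al}}$, and write $\epsilon=\epsilon_q$, $e=e_q$.

Using $\iota$, we extend $\nu$ to a character $\cO_{K,q}^\times\to W^\times$. Its reduction identifies
\[
G_q=\cO_{K,q}^\times/(\Z_q+q\cO_{K,q})^\times
\]
with the group of $e^{\mathrm{th}}$ roots of unity. Let $\cR$ be a set of ideles with trivial $q$-component representing $\Pic(\cO_{c'})$. The products $ut$, with $u\in G_q$ and $t\in\cR$, represent $\Pic(\cO_{c'q})$.

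\subsection{The congruence}

Write $\theta=\theta'\theta_q$, where $\theta'$ has conductor $c'$ and $\theta_q$ is a character of $G_q$.

\begin{Thm}\label{congruence}
Suppose that $\theta_q\ne1$, and that $j$ and $j'>k$ are integers with
\begin{equation}\label{match}
\theta_q\equiv\nu^{\,j-\epsilon j'}.
\end{equation}
Assume that $P(g,\psi')$ is a unit for all $g\in\cF$ and $\psi'\in X(\theta',j')$. Let $\psi\in X(\theta,j)$.
\begin{enumerate}
\item If $q$ is split and $j\ge k$, then $P(g,\psi)\ne0$ for all $g\in\cF$.
\item If $q$ is split and $j=0$, then $\kappa_{\psi,\iota}\neq0$.
\item If $q$ is inert and $k\le j\le q-j'$, then $P(g,\psi)\neq0$ for all $g\in\cF$.
\end{enumerate}
\end{Thm}

The proof occupies the rest of the section. In the next lemma $\theta_q$ may be trivial.

\begin{Lem}\label{companion}
Assume (\ref{match}), for any integers $j,j'$, and let $\psi\in X(\theta,j)$. There is a $\psi'\in X(\theta',j')$ such that, on ideles with trivial $q$-component, $\psi'\equiv\psi$ if $q$ is split and $\psi'\equiv\psi^q$ if $q$ is inert.
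\end{Lem}

\begin{proof}
On such ideles all our characters take unit values, by (\ref{values}). Let $\alpha\in K^\times$ be a unit at $q$, and let $\alpha^{(q)}$ be its part away from $q$. Then
\[
\psi(\alpha^{(q)})=\nu(\alpha)^j\theta_q(\alpha)^{-1}\equiv\nu(\alpha)^{\epsilon j'}.
\]
In the inert case $\nu^q\equiv\nu^{-1}$. So the reduction of $\psi$, respectively $\psi^q$, differs from that of a given element of $X(\theta',j')$ by a character of $\Pic(\cO_K)$. Twist the given element by the Teichm\"uller lift of this character.
\end{proof}

Let $\mathbb X$ be the $q$-divisible group of the reduction of $A$, and let $\cD$ be its deformation space, a formal disc over $W$. A point of $\cD$ is a pair $(X,\rho)$, where $\rho$ is an isomorphism from $\mathbb X$ to the special fiber of $X$. The group $A[q^\infty]$ gives a point $o\in\cD(W)$.

Let $\cH$ be the de Rham bundle on $\cD$. On the rigid generic fiber of $\cD$, the basis $\omega,\eta$ of the fiber at $o$ extends to a horizontal basis of $\cH$. The Hodge line is spanned by $\omega+w\eta$ for a meromorphic function $w$. By the Kodaira--Spencer isomorphism, $dw$ generates the cotangent space at $o$ over $W$. An element $u\in\cO_{K,q}^\times$ acts on $\cD$ by $(X,\rho)\mapsto(X,\rho u^{-1})$. This action fixes $o$, lifts to $\cH$, and satisfies
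\begin{equation}\label{equivariance}
w\circ u=\nu(u)\,w.
\end{equation}

Let $t\in\cR$ and $\Lambda=t\cO_{c'}$. Then $\varphi_\Lambda$ is an isomorphism on $q$-divisible groups. By the Serre--Tate theorem, $\cD$ is also the deformation space of the reduction of $x_\Lambda$. Hence $g\in\cF$ pulls back to a $k$-fold differential $g_t$ on $\cD$, defined over $W$. The germ of $w$ at $o$ is $w_\Lambda$.

To identify $w$ at other points we use the following standard fact \cite{BO}. Under the horizontal trivialization, the map on de Rham cohomology induced by a quasi-isogeny is the map on crystalline cohomology induced by its reduction.

\subsection{Split primes}\label{split}

Suppose $q\cO_K=\mathfrak q\bar{\mathfrak q}$, with $\mathfrak q$ the prime determined by $\iota$. Let $\varpi$ be the idele equal to $q$ at $\mathfrak q$ and to $1$ elsewhere. By \cite{Katz}, the disc $\cD$ is a formal torus with a coordinate $T$ such that
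\[
T(o)=1,\qquad w=\Omega\log T\quad(\Omega\in W^\times),\qquad T\circ u=T^{\nu(u)}.
\]
The last exponent is forced by (\ref{equivariance}). Define a $W$-valued measure $\mu_t$ on $\Z_q$ by
\[
g_t=\Big(\int_{\Z_q}T^x\,d\mu_t(x)\Big)\Big(\frac{dT}{T}\Big)^k .
\]

Let $\Lambda=t\cO_{c'}$. The sublattices of index $q$ in $\varpi^{-1}\Lambda$ are
\[
\Lambda,\qquad\bar\varpi\varpi^{-1}\Lambda,\qquad\text{and}\qquad\Lambda_u=\varpi^{-1}ut\cO_{c'q}\quad(u\in G_q).
\]
Of the corresponding isogenies onto $A_{\varpi^{-1}\Lambda}$, only the second has separable reduction. Hence the quasi-isogeny $A_\Lambda\dashrightarrow A_{\Lambda_u}$ reduces to an isomorphism. It follows that $A_{\Lambda_u}$ defines a point $x_u$ of $\cD$, independent of $t$, at which the germ of $w$ is $w_{\Lambda_u}$.

We have $x_u=u\cdot x_1$. The point $x_1$ differs from $o$ and is fixed by $1+q\cO_{K,q}$. So $\zeta=T(x_1)$ is a primitive $q^{\mathrm{th}}$ root of unity, and $T(x_u)=\zeta^{\nu(u)}$. For $j\ge k$ we obtain
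\begin{equation}\label{moments}
\begin{aligned}
\Phi_j(g,\Lambda)&=\Omega^{-j}\int_{\Z_q}x^{j-k}\,d\mu_t,\\
\Phi_j(g,\Lambda_u)&=\Omega^{-j}\int_{\Z_q}\zeta^{\nu(u)x}x^{j-k}\,d\mu_t .
\end{aligned}
\end{equation}

Use $\nu$ to view $\theta_q$ as a character of $\Z_q^\times$. For any $j\in\Z$ and $\psi\in X(\theta,j)$ put
\[
S(g,\psi)=\sum_{t\in\cR}\psi(t)\int_{\Z_q^\times}\theta_q(x)^{-1}x^{j-k}\,d\mu_t .
\]
Under the hypotheses of Theorem \ref{congruence}, take $\psi'$ as in Lemma \ref{companion}. Since $j'>k$, the function $x^{j'-k}$ is divisible by $q$ on $q\Z_q$. Therefore
\begin{equation}\label{unit}
S(g,\psi)\equiv\sum_{t\in\cR}\psi'(t)\int_{\Z_q}x^{j'-k}\,d\mu_t=\Omega^{j'}P(g,\psi')\not\equiv0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{congruence}(a)]
Let $\mathfrak g=\sum_{u\in G_q}\theta_q(u)\zeta^{\nu(u)}$, a nonzero Gauss sum. By (\ref{moments}),
\[
P(g,\psi)=\psi(\varpi)^{-1}\Omega^{-j}\,\mathfrak g\,S(g,\psi),
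\]
and this is nonzero by (\ref{unit}).
\end{proof}

The following will be needed in \S\ref{S:base}.

\begin{Lem}\label{euler}
If $\theta_q=1$ and $j\ge k$, then $S(g,\psi)=\Omega^j\,\mathcal E(g,\psi)P(g,\psi)$, where
\[
\mathcal E(g,\psi)=1-q^{-k}a_q(g)\psi(\varpi)+q^{-1}\psi(\varpi)^2 .
\]
The number $\mathcal E(g,\psi)$ is nonzero, its conjugates have absolute value at most $4$, and $q^{3j}\mathcal E(g,\psi)$ is an algebraic integer.
\end{Lem}

\begin{proof}
Add the formulas (\ref{moments}) for $\Lambda$ and for all the $\Lambda_u$, and apply Lemma \ref{basic}(d). This gives
\[
q\,\Omega^{-j}\int_{q\Z_q}x^{j-k}d\mu_t=q^{1-k}a_q(g)\Phi_j(g,\varpi^{-1}\Lambda)-\Phi_j(g,\bar\varpi\varpi^{-1}\Lambda).
\]
Sum against $\psi(t)$ and use $\psi(\varpi\bar\varpi)=1$ to obtain the identity. The other claims follow from (\ref{values}) and Deligne's bound for $a_q(g)$.
\end{proof}

\subsection{The Abel--Jacobi image}

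Keep the notation of \S\ref{split}, with $g=f$. For a Heegner cycle $y$, take the Bloch--Kato logarithm of its local Abel--Jacobi class at $\iota$, and pair it with the de Rham class of $f$. Call the result $\log_f(y)$. Extended linearly, $\log_f$ vanishes on the kernel of $\Psi_{f,\iota}$.

\begin{Lem}\label{tiny}
There is a constant $C_1\neq0$, independent of $t$ and $u$, such that
\[
\log_f(y_{\Lambda_u})-\log_f(y_\Lambda)=C_1\int_o^{x_u}w^{k-1}\frac{f_t}{(dw)^{k-1}} .
\]
\end{Lem}

\begin{proof}
This is the difference of two instances of the formula of \cite[\S3]{BDP} expressing $\log_f$ as a value of the Coleman primitive of $f$. That formula is applied to conductors divisible by $q$ in \cite[\S4]{CH}. Since the base field in \cite{BDP} is unramified, we recall the argument.

Work on $X=X_1(N)$ over a sufficiently large finite extension of $\Q_q$. Use parabolic de Rham cohomology with coefficients in $\mathcal L=\mathrm{Sym}^{2k-2}\cH$. Each choice of $\Gamma_1(N)$ structure identifies $\cD$ with a residue disc of $X$, and it suffices to treat one choice. Identify $\mathrm{Sym}^2\cH$ with the bundle of traceless endomorphisms of $\cH$. Then $\sqrt D$ is a horizontal section over the disc. Its $(k-1)^{\mathrm{st}}$ power is a horizontal section $\Theta$ of $\mathcal L$. Up to a fixed scalar, $\Theta$ specializes at each $x\in\{o,x_u\}$ to the class of the Heegner cycle in the fiber.

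The Abel--Jacobi class at $x$ is the pullback along $\Theta(x)$ of the Gysin extension, whose de Rham realization is
\[
0\to H^1(X,\mathcal L)\to H^1(X\smallsetminus\{x\},\mathcal L)\to\mathcal L_x(-1)\to0 .
\]
The crystalline comparison theorem holds over a ramified base. It shows that the logarithm is the difference of two lifts of $\Theta(x)$: a lift $\delta_x\in\mathrm{Fil}^k$, and the unique lift of Frobenius weight $2k$. For $\delta_x$ we may take a meromorphic cusp form of weight $2k$ whose only pole is at $x$, with polar part a multiple of $(dw/w)^k$.

Restrict to the complement of a closed disc containing $o$ and $x_u$. This identifies the two middle terms with the same rigid cohomology group, so the two Frobenius lifts agree. Up to a constant, the left side of the lemma is therefore the cup product of $f$ with $\delta_{x_u}-\delta_o$. Let $F$ be a section of $\mathcal L$ over the residue disc with $\nabla F=f$. By Coleman's formula for the cup product \cite[\S3.5]{BDP}, we must compute the sum of the residues of $\langle F,\delta_{x_u}-\delta_o\rangle$ in the disc.

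If $F(x)=0$, the pairing of $F$ with the Hodge line of $\mathcal L$ vanishes to order at least $2k-1$ at $x$. Hence in general the residue of $\langle F,\delta_x\rangle$ is $\langle F,\Theta\rangle(x)$, and the sum of the residues is $\int_o^{x_u}\langle f,\Theta\rangle$. Finally, the Kodaira--Spencer map identifies $dw$, up to sign, with the endomorphism $\left(\begin{smallmatrix}-w&1\\-w^2&w\end{smallmatrix}\right)$ in the basis $\omega,\eta$. Its trace against $\sqrt D$ is $-2\sqrt D\,w$. So $\langle f,\Theta\rangle$ is a fixed nonzero multiple of $w^{k-1}f_t/(dw)^{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}(b)]
The differential in Lemma \ref{tiny} is
\[
(\log T)^{k-1}\Big(\int_{\Z_q}T^xd\mu_t\Big)\frac{dT}T .
\]
The part coming from $q\Z_q$ is a pullback under $T\mapsto T^q$, so its integral between two $q^{\mathrm{th}}$ roots of unity is zero. Integrate the part coming from $\Z_q^\times$ by parts $k-1$ times. As $\log T$ vanishes at both endpoints, we find
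\[
\log_f(y_{\Lambda_u})=b_t+C_2\int_{\Z_q^\times}\zeta^{\nu(u)x}x^{-k}\,d\mu_t .
\]
Here $C_2=(-1)^{k-1}(k-1)!\,C_1$, and $b_t$ is independent of $u$. Since $\theta_q\neq1$, the terms $b_t$ disappear on summing against $\psi$. Thus
\[
\log_f(y_\psi)=C_2\,\psi(\varpi)^{-1}\,\mathfrak g\,S(f,\psi),
\]
which is nonzero by (\ref{unit}).
\end{proof}

\subsection{Inert primes}

Now let $q$ be inert, so that $e=q+1$. The points we need are quasi-canonical liftings \cite{Gro}, and $w$ is the period map of \cite{GH}. The few facts required can be derived directly.

The group $\mu_{q^2-1}\subset\cO_{K,q}^\times$ has order prime to $q$ and surjects onto $G_q$. From now on $u$ denotes an element of this group. By averaging, choose a coordinate $z$ on $\cD$ with $z(o)=0$ and $z\circ u=\nu(u)z$.

\begin{Lem}\label{ode}
There are power series $Y_0,Y_1\in W[1/q][[z]]$, convergent on the open unit disc, and a unit $\Omega\in W^\times$, such that
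\[
w=\Omega\,Y_1/Y_0,\qquad Y_0Y_1'-Y_1Y_0'=1,\qquad Y_0\equiv1\pmod{z^e},
\]
and such that $Y_1=z\sum_{i\ge0}c_iz^{ie}$ with $c_0=1$ and $v(c_i)\ge-i/2$.
\end{Lem}

\begin{proof}
Choose a generator $\tilde\omega$ of the Hodge line over $W[[z]]$ which is an eigenvector for $\mu_{q^2-1}$. The function $\langle\tilde\omega,\nabla_z\tilde\omega\rangle$ is a unit and an eigenfunction, hence invariant. Dividing $\tilde\omega$ by its square root, we may assume that it equals $1$. Differentiation then gives $\nabla_z^2\tilde\omega=b\,\tilde\omega$ with $b\in W[[z]]$. By equivariance $z^2b=\sum_{r\ge1}b_rz^{re}$.

The values of $\tilde\omega$ and $\nabla_z\tilde\omega$ at $o$ form an eigenbasis, so they are unit multiples of $\omega$ and $\eta$. Let $Y_0,Y_1$ be the coordinates of $\tilde\omega$ in the horizontal extension of this basis. They are the solutions $1+O(z^2)$ and $z+O(z^2)$ of $Y''=bY$. This proves everything except the estimate.

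For the estimate, use the recursion $ie(ie+1)c_i=\sum_{r=1}^ib_rc_{i-r}$. It gives
\[
-v(c_i)\le\sum_{r=1}^i\big(v(r)+v(re+1)\big).
\]
The right side is zero for $i\le q-2$. For $i\ge q-1$ it is at most
\[
\frac{2i}{q-1}+\log_q(ie+1)\le\frac{4i}{q-1},
\]
and this is at most $i/2$ because $q>11$.
\end{proof}

Fix a continuous automorphism $\sigma$ of $\C_q$ inducing Frobenius on the residue field. For $\Lambda=t\cO_{c'}$, now put $\Lambda_u=ut\cO_{c'q}\subset\Lambda$. The isogeny $A_{\Lambda_u}\to A_\Lambda$ has degree $q$ and supersingular reduction. Its reduction is therefore Frobenius followed by an isomorphism. This isomorphism makes $A_{\Lambda_u}^\sigma$, with its level structure, a deformation of the reduction of $x_\Lambda$. We obtain points $x_u=u\cdot x_1$ of $\cD$, independent of $t$.

Under this identification $\varphi_{\Lambda_u}^\sigma$ reduces to the inverse of the Frobenius isogeny of $\mathbb X$. The crystalline Frobenius is $\sigma$-linear and commutes with $\cO_K$, so it interchanges the lines spanned by $\omega$ and $\eta$. Consequently
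\begin{equation}\label{inversion}
w_{\Lambda_u}^\sigma\ \text{ is the germ at }x_u\text{ of }\ C_3/w,
\end{equation}
for a constant $C_3\neq0$ independent of $t$ and $u$.

Put $\pi=z(x_1)$, so that $z(x_u)=\nu(u)\pi$. By (\ref{inversion}), $w$ has a pole at $x_1$, and hence $\pi\ne0$. The inertia group permutes the isogenies of degree $q$ onto $A$, and so it permutes the points $x_u$. It follows that $\pi^e\in qW$.

\begin{proof}[Proof of Theorem \ref{congruence}(c)]
Write $(g^\sigma)_t=G_t(z)(dz)^k$ with $G_t=\sum_nG_{t,n}z^n\in W[[z]]$. Put $m=j-k$ and $n_0=j'-k$, so that $0<n_0<e$. Take $\psi'$ as in Lemma \ref{companion}. Since $w\equiv\Omega z\pmod{z^{e+1}}$, we have
\[
P(g^\sigma,\psi')=\Omega^{-j'}n_0!\sum_{t\in\cR}\psi'(t)G_{t,n_0}.
\]
The left side is a unit by hypothesis, and $\psi'(t)\equiv\psi(t)^\sigma$. Therefore
\begin{equation}\label{inert unit}
\sum_{t\in\cR}\psi(t)^\sigma G_{t,n_0}\not\equiv0 .
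\end{equation}

By Lemma \ref{ode}, $d(1/w)$ is a constant multiple of $dz/Y_1^2$. So (\ref{inversion}) gives, for a nonzero constant $C_4$ independent of $t$ and $u$,
\[
\Phi_j(g,\Lambda_u)^\sigma=C_4\Big(Y_1^2\frac d{dz}\Big)^m\big(Y_1^{2k}G_t\big)\Big|_{z=\nu(u)\pi}.
\]
Substitute $z=\pi s$ and put $Y(s)=Y_1(\pi s)/\pi$. By Lemma \ref{ode} and the inclusion $\pi^e\in qW$, the series $Y/s$ is a restricted power series in $s^e$ with integral coefficients, and $Y\equiv s$. It follows that
\[
T_n(s)=\Big(Y^2\frac d{ds}\Big)^m\big(Y^{2k}s^n\big)
\]
is $s^{n+k+j}$ times an integral restricted power series in $s^e$. Moreover
\[
T_n(1)\equiv(n+2k)(n+2k+1)\cdots(n+2k+m-1).
\]
With $C_5=C_4\pi^{k+j}$ we get
\[
\Phi_j(g,\Lambda_u)^\sigma=C_5\sum_{n\ge0}G_{t,n}\,\pi^n\,T_n(1)\,\nu(u)^{n+k+j}.
\]

By (\ref{match}), $\theta_q(u)^\sigma=\nu(u)^{-j-j'}$. Summation over $G_q$ therefore retains only the terms with $n\equiv n_0\pmod e$:
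\[
P(g,\psi)^\sigma=e\,C_5\,\pi^{n_0}\sum_{i\ge0}\pi^{ie}\,T_{n_0+ie}(1)\sum_{t\in\cR}\psi(t)^\sigma G_{t,n_0+ie}.
\]
The terms with $i\ge1$ are divisible by $q$. The number $T_{n_0}(1)$ is congruent to the product of the integers from $j'+k$ to $j'+j-1$, which is a unit as $j+j'\le q$. By (\ref{inert unit}) the term with $i=0$ is a unit. Hence $P(g,\psi)\neq0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Characters with fixed ramification}\label{S:base}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Call an integer $j\ge k$ \emph{regular for} $\theta$ if $P(g,\psi)\neq0$ for all $g\in\cF$ and all $\psi\in X(\theta,j)$. In this section we bound the number of irregular $j$ by a power of the conductor (Theorem \ref{base}). Finiteness alone is closely related to the nonvanishing of the $p$-adic $L$-function of \cite{BDP}, for which see \cite{Hsi,CH}. It is the uniformity that we need.

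Let $\Xi=\bigcup_jX(1,j)$. This is an extension of $\Z$ by the character group of $\Pic(\cO_K)$, and it acts simply transitively on $X(\theta)=\bigcup_jX(\theta,j)$. Let $\Xi_0\subset\Xi$ be the subgroup of characters trivial on
\[
U=\hat\cO_K^\times\cdot\prod_{p\mid D}K_p^\times .
\]
As in \cite{Cor}, the ramified primes require separate treatment.

\subsection{A first nonzero sum}

\begin{Lem}\label{start}
Let $\theta$ have conductor $c$ and let $g\in\cF$. Every $\Xi_0$-orbit in $X(\theta)$ contains a $\psi$ with $P(g,\psi)\neq0$ whose type satisfies $k\le j\ll c^3$.
\end{Lem}

\begin{proof}
The orbit consists of the characters with a given restriction $\rho$ to $U$. This restriction factors through the finite group $\bar U=U/\hat\cO_c^\times\prod_{p\mid D}\Q_p^\times$. Consider
\[
F=\sum_{u\in\bar U}\rho(u)\,g_{u\cO_c},
\]
a cusp form on $\Gamma(N|D|c)$. We claim that $F\neq0$.

Let $\Lambda,\Lambda'$ be lattices which agree at the primes dividing $N$, and let $d_p$ be their distance in the tree at $p$. Averaging $g_{\Lambda'}$ over the congruence subgroup attached to $\Lambda$ shows that the normalized Petersson product is
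\[
\langle g_\Lambda,g_{\Lambda'}\rangle=\langle g,g\rangle\prod_p\phi_p(d_p).
\]
Here $\phi_p$ is the spherical function of $g$ at $p$, with
\[
\phi_p(0)=1,\qquad\phi_p(1)=\frac{p^{1-k}a_p(g)}{p+1},\qquad1-\phi_p(2)=\frac{p+1}p\big(1-\phi_p(1)^2\big).
\]
By Deligne's bound $|\phi_p(1)|<1$.

Thus $\langle F,F\rangle$ is a positive multiple of a product of local sums. At $p\mid D$ the sum is $1\pm\phi_p(1)$. At $p^n\,\|\,c$, the distance from $\cO_c$ to $u\cO_c$ is $2(n-i)$, where $i\le n$ is maximal with $u\in(\Z_p+p^i\cO_{K,p})^\times$. The character $\theta_p$ sums to zero over each of these subgroups with $i<n$. So the local sum is $1-\phi_p(2)$. All the factors are nonzero, and the claim follows.

By the valence formula, $F$ vanishes at $\tau_0$ to some order $m\ll c^3$. For $j=k+m$, Lemma \ref{basic}(c) gives $\sum_{u\in\bar U}\rho(u)\Phi_j(g,u\cO_c)\ne0$. Expand the function $t\mapsto\Phi_j(g,t\cO_c)$ in the characters $\psi^{-1}$, where $\psi$ has type $j$ and is trivial on $\hat\cO_c^\times$. We find that $P(g,\psi)\ne0$ for some such $\psi$ restricting to $\rho$.
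\end{proof}

\subsection{Auxiliary primes}

Let $p\nmid B$ be split and let $\iota:\Qal\hookrightarrow\Qal_p$. By Lemma \ref{companion}, there is a $\xi_\iota\in X(1,p-1)$ which is congruent to $1$ on ideles with trivial $p$-component. Since $p\nmid h$, it is unique, and by (\ref{values}) its values on such ideles lie in $1+p\Z_p$.

\begin{Lem}\label{zeros}
Let $\theta$ have conductor $c$ prime to $p$. Suppose that $\psi\in X(\theta,j)$ with $j\ge k$, and that $P(g,\psi)\neq0$. Then the number of integers $n\ge0$ with $P(g,\psi\xi_\iota^n)=0$ is $O_p(c^4j^2)$.
\end{Lem}

\begin{proof}
Apply \S\ref{split} with $q=p$ and $c'=c$. We have
\[
S(g,\psi\xi_\iota^n)=\sum_{t\in\cR}\psi(t)\int_{\Z_p^\times}x^{j-k}\big(\xi_\iota(t)x^{p-1}\big)^nd\mu_t=\sum_{r\ge0}s_rn^r,
\]
where $v(s_r)\ge r-v(r!)\ge r/2$. By Lemma \ref{euler}, $s_0\neq0$. By Strassmann's theorem the series has at most $2v(s_0)$ zeros in $\Z_p$.

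By Lemma \ref{euler} and Proposition \ref{height}, the number $p^{3j}(Bc)^j\mathcal E(g,\psi)P(g,\psi)$ is a nonzero algebraic integer of degree at most $Bc^3$. Its conjugates are bounded by $4p^{3j}(Bcj)^{2j}$. Taking the norm gives $v(s_0)\ll_pc^3j\log(2cj)$. Now apply Lemma \ref{euler} to $\psi\xi_\iota^n$.
\end{proof}

\begin{Lem}\label{generation}
For any $M$, the subgroup of $\Xi$ generated by the $\xi_\iota$ with $p>M$ contains $\Xi_0$.
\end{Lem}

\begin{proof}
This subgroup has finite index. Let $\phi$ be a character of $\Xi$ trivial on it. We must show that $\phi$ is trivial on $\Xi_0$.

On the character group of $\Pic(\cO_K)$, the map $\phi$ is evaluation at an idele $t$, which we take to have finite support. Then $\xi(t)/\phi(\xi)$ depends only on the type $j$ of $\xi$, and so equals $\gamma^j$ for some $\gamma\in\Qal$. For all large split $p$, and all $\iota$ above $p$, we get
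\[
\iota(\gamma)^{p-1}=\iota(\xi_\iota(t))\equiv1 .
\]
Thus all but finitely many primes of $K$ of degree one split completely in $K(\gamma)$. By the Chebotarev theorem, $\gamma\in K$.

Take $\xi$ of type $1$ and use (\ref{values}). We see that $\gamma$ has norm one and generates $\mathfrak t/\bar{\mathfrak t}$. By Hilbert's Theorem 90, $\gamma=\nu(\alpha)$ with $\alpha\in K^\times$. Hence $\phi(\xi)=\xi(t\alpha^{-1})$ for all $\xi$. The ideal of $t\alpha^{-1}$ is equal to its conjugate, so $t\alpha^{-1}\in\hat\Q^\times U$. Every element of $\Xi_0$ is trivial on this group.
\end{proof}

\subsection{The number of irregular types}

\begin{Thm}\label{base}
Let $\varepsilon>0$. There are a finite set $\mathcal P$ of primes, with $\sum_{p\in\mathcal P}1/p<\varepsilon$, and a constant $\beta>0$ with the following property. If the conductor $c$ of $\theta$ is divisible by no prime in $\mathcal P$, then at most $(2c)^\beta$ integers $j\ge k$ are irregular for $\theta$.
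\end{Thm}

\begin{proof}
Choose successively characters $\xi_1,\xi_2,\dots$ of the form $\xi_\iota$, with residue characteristics $p_i>2^i/\varepsilon$. As long as the group generated so far does not contain $\Xi_0$, Lemma \ref{generation} lets us choose the next character outside that group. Since $\Xi$ is finitely generated, we reach $\Xi_0\subset\langle\xi_1,\dots,\xi_s\rangle$. Put $\mathcal P=\{p_1,\dots,p_s\}$ and $M=[\Xi:\langle\xi_1\rangle]$. In this proof, call a quantity \emph{small} if it is at most a power of $2c$ with exponent independent of $\theta$.

Fix $g\in\cF$ and an orbit of $\langle\xi_1\rangle$ in $X(\theta)$. By Lemma \ref{start}, the orbit has the form $\psi_0\xi_2^{a_2}\cdots\xi_s^{a_s}\langle\xi_1\rangle$, where $\psi_0$ has small type at least $k$ and $P(g,\psi_0)\neq0$. By Lemma \ref{zeros}, there is a small $n_2\ge0$ with $n_2\equiv a_2\pmod M$ and $P(g,\psi_0\xi_2^{n_2})\neq0$. Repeat this with $\xi_3,\dots,\xi_s$. We obtain an element $\psi_1$ of the given orbit, of small type, with $P(g,\psi_1)\neq0$.

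The number of $n<0$ for which $\psi_1\xi_1^n$ has type at least $k$ is small. By Lemma \ref{zeros}, so is the number of $n\ge0$ with $P(g,\psi_1\xi_1^n)=0$. Sum over the $M$ orbits and over $g$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonvanishing for almost all characters}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Adding one prime to the conductor}

For $\theta$ of conductor $c$, let $\Pi(\theta,J)$ be the product of the nonzero numbers among
\[
(Bc)^jP(g,\psi),\qquad g\in\cF,\quad k\le j\le J,\quad\psi\in X(\theta,j).
\]
It is a nonzero algebraic integer. Call a prime $q$ \emph{obstructed for} $\theta$ if $\Pi(\theta,q^{1/4})/q$ is an algebraic integer.

\begin{Lem}\label{obstructed}
For $Q\ge2$, the number of primes $Q<q\le2Q$ obstructed for $\theta$ is $O(Q^{1/2}\log(cQ))$.
\end{Lem}

\begin{proof}
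Their product divides $\Pi(\theta,J)$ with $J=(2Q)^{1/4}$. By Proposition \ref{height}(a), every conjugate of this number is at most $\exp(O(J^2\log(2cJ)))$ in absolute value. Take norms.
\end{proof}

For the rest of this subsection, let $\theta=\theta'\theta_q$ have conductor $c'q$, where $q\nmid Bc'$. Put
\[
d=\ord(\theta_q),\qquad i_q=e_q/d .
\]

\begin{Lem}\label{embedding}
Let $\iota_0:\Qal\hookrightarrow\Qal_q$, and write $\iota_0\theta_q\equiv\nu^{i_qa_0}$. Let $a$ be an integer such that
\begin{equation}\label{allowed}
\gcd(a,d)=1,\qquad a\equiv a_0\pmod{\gcd(d,B\cdot\ord(\theta'))}.
\end{equation}
Then there is an embedding $\iota$, equal to $\iota_0$ on $K$, with $\iota\theta_q\equiv\nu^{i_qa}$ and with the following property. For each $j'\ge k$, if the numbers $P(g,\psi')$ with $g\in\cF$ and $\psi'\in X(\theta',j')$ are all units under $\iota_0$, then they are all units under $\iota$.
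\end{Lem}

\begin{proof}
The integer $a_0$ is prime to $d$. So there is $b\in\hat\Z^\times$ with $b\equiv1\pmod{B\cdot\ord(\theta')}$ and $a_0b\equiv a\pmod d$. By the choice of $B$, this $b$ is the cyclotomic character of some $\sigma\in\Gal(\Qal/H)$. Take $\iota=\iota_0\circ\sigma$. Since $\sigma$ fixes $\theta'$, equation (\ref{galois}) shows that it permutes the numbers $P(g,\psi')$ up to roots of unity.
\end{proof}

\begin{Prop}\label{step}
Suppose that $q\nmid\ord(\theta')$ and that $q$ is not obstructed for $\theta'$. Let $J\le q^{1/4}$, and let $R$ be the number of integers in $[k,J]$ which are irregular for $\theta'$. Assume
\begin{equation}\label{room}
J>k+B\,i_q\,\gcd(e_q,\ord(\theta'))\,\mathbf d(e_q)\,\big(R+\mathbf d(e_q)\big).
\end{equation}
Then every $j$ with $k\le j\le q/2$ is regular for $\theta$. If $q$ is split, then every $j\ge k$ is regular for $\theta$, and for each $\chi\in X(\theta,0)$ there is an $\iota:\Qal\hookrightarrow\Qal_q$ with $\kappa_{\chi,\iota}\ne0$.
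\end{Prop}

\begin{proof}
By Proposition \ref{height}(b), $\Pi(\theta',q^{1/4})$ lies in a number field unramified at $q$. It is not divisible by $q$, so it is a unit under some embedding $\iota_0$. Hence each of its factors is a unit under $\iota_0$.

Fix $j$, either $0$ or as in the statement, and define $a_0$ as in Lemma \ref{embedding}. To an integer $a$ attach $j'=\epsilon_q(j-i_qa)$. The condition $k<j'\le J$ confines $a$ to a half-open interval of length $(J-k)/i_q$. By inclusion and exclusion, the number of $a$ in this interval satisfying (\ref{allowed}) is at least
\[
\frac{J-k}{i_q\gcd(d,B\cdot\ord(\theta'))}\prod_{p\mid d}\Big(1-\frac1p\Big)-\mathbf d(d).
\]
The product is at least $1/\mathbf d(d)$, so this number exceeds $R$ by (\ref{room}). We may therefore choose $a$ with $j'$ regular for $\theta'$.

The embedding given by Lemma \ref{embedding} now satisfies the hypotheses of Theorem \ref{congruence}. In the inert case note that $j+j'\le q/2+q^{1/4}\le q$. That theorem gives all the assertions.
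\end{proof}

\subsection{Typical characters}

For $n\mid c$ with $\gcd(n,c/n)=1$, write $\theta_n=\prod_{p\mid n}\theta_p$.

\begin{Lem}\label{typical}
Fix $0<\delta<1$ and put $Z=C^\delta$. For all but $o(C^2)$ inertial characters $\theta$ of conductor $c\le C$, every prime $q>Z$ dividing $c$ satisfies:
\begin{enumerate}
\item $q^2\nmid c$;
\item $i_q=e_q/\ord(\theta_q)\le Z^{1/20}$;
\item $\gcd(qe_q,\ord(\theta_{c/q}))\le Z^{1/20}$;
\item $q$ is not obstructed for any of the characters $\theta_n$ with $q\nmid n$.
\end{enumerate}
\end{Lem}

\begin{proof}
Recall that at most $c$ inertial characters have conductor $c$. Condition (a) fails for $O(C/Z)$ conductors, and we assume it from now on.

Given $c$ and $q$, at most $2c/i$ characters have $i_q=i$. So the number of $\theta$ for which (b) fails is at most
\[
\sum_{Z<q\le C}\frac Cq\cdot\frac{2C\,\mathbf d(e_q)}{Z^{1/20}}=o(C^2).
\]

For (c), let $m$ be a power of a prime $r$. If $m$ divides the order of an inertial character of conductor $n$, then either $m\mid n$, or $n$ has a prime divisor $p\equiv\pm1\pmod m$. By the Brun--Titchmarsh inequality, the number of such $n\le C/q$ is at most
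\[
\frac Cq\Big(\frac1m+\sum_{\substack{p\le C\\p\equiv\pm1\ (m)}}\frac1p\Big)\ll\frac Cq\cdot\frac{\log\log C}m .
\]
Let $\lambda(n)$ be the exponent of $\hat\cO_K^\times/\hat\cO_n^\times$. Multiply the last bound by $\log r$ and sum over the prime powers $m\mid qe_q$. This gives
\[
\sum_{n\le C/q}\log\gcd(qe_q,\lambda(n))\ll\frac Cq(\log\log C)^2 .
\]
Since $\sum_{Z<q\le C}1/q=O_\delta(1)$, condition (c) can fail only for $O_\delta(C(\log\log C)^2/\log C)$ conductors.

For (d), fix $n$, a character $\theta'$ of conductor $n$, and a prime $q\nmid n$. The number of $\theta$ with $\theta_n=\theta'$ and $q\mid c$ is at most
\[
\sum_{m\le C/(nq)}qm\le\frac{C^2}{n^2q}.
\]
By Lemma \ref{obstructed}, the sum of $1/q$ over the primes $Z<q\le C$ obstructed for $\theta'$ is $O(Z^{-1/2}\log C)$. Summing over $\theta'$ and over $n\le C$ gives $O(C^2Z^{-1/2}\log^2C)$.
\end{proof}

\begin{Thm}\label{main}
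All but $o(C^2)$ inertial characters $\theta$ of conductor $c\le C$ have the following properties.
\begin{enumerate}
\item Every $j\ge k$ is regular for $\theta$.
\item The conductor $c$ has a split prime divisor. If $\ell$ is the largest one, then for every $\chi\in X(\theta,0)$ there is an $\iota:\Qal\hookrightarrow\Qal_\ell$ with $\kappa_{\chi,\iota}\neq0$.
\end{enumerate}
\end{Thm}

\begin{proof}
Fix $0<\varepsilon<1$. We discard $O(\varepsilon C^2)+o(C^2)$ characters and prove (a) and (b) for the rest, once $C$ is large.

Take $\mathcal P$ and $\beta$ from Theorem \ref{base}. Discard the conductors divisible by a prime in $\mathcal P$. There are at most $\varepsilon C$ of them.

Put $\gamma=\varepsilon^2$. By the upper bound sieve, the number of $c\le C$ with no split prime divisor exceeding $C^\gamma$ is
\[
\ll C\prod_{\substack{C^\gamma<p\le C\\p\text{ split}}}\Big(1-\frac1p\Big)\ll\varepsilon C .
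\]
The same holds for inert primes. Discard both sets of conductors.

Choose $0<\delta<\gamma$, put $Z=C^\delta$, and let $c_0$ be the part of $c$ composed of primes at most $Z$. We have
\[
\sum_{c\le C}\log c_0\le C\sum_{p\le Z}\frac{\log p}{p-1}\ll\delta\,C\log C .
\]
If $\delta$ is small enough, then $c_0\le C^{\gamma/(10\beta)}$ for all but $\varepsilon C$ conductors. Discard the others, and discard also the characters excluded by Lemma \ref{typical}.

For a remaining $\theta$, write $c=c_0q_1\cdots q_s$ with distinct primes $q_r>Z$. Order them so that $q_1$ is inert and exceeds $C^\gamma$, and so that $q_s=\ell$. Let $\theta^{(r)}$ be the part of $\theta$ at $c_0q_1\cdots q_r$. We apply Proposition \ref{step} successively for $r=1,\dots,s$, with $q=q_r$ and $\theta'=\theta^{(r-1)}$. For large $C$, Lemma \ref{typical} shows that $q\nmid B\cdot\ord(\theta')$, that $q$ is not obstructed for $\theta'$, and that
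\[
i_q\gcd(e_q,\ord(\theta'))\le Z^{1/10}.
\]
Also $\mathbf d(e_q)\le C^{o(1)}$. It remains to verify (\ref{room}).

For $r=1$ take $J=C^{\gamma/4}$. Theorem \ref{base} gives $R\le2^\beta C^{\gamma/10}$. The right side of (\ref{room}) is then at most $C^{\gamma/5+o(1)}$, which is less than $J$.

For $r>1$ take $J=Z^{1/4}$. Since $J\le q_{r-1}/2$, the previous step gives $R=0$. The right side of (\ref{room}) is then at most $Z^{1/10}C^{o(1)}$, which is again less than $J$.

The last prime $q_s=\ell$ is split, so the last step yields (a) and (b).
\end{proof}

\subsection{Selmer groups, Griffiths groups, and central values}\label{main proof}

We use the following extension of Kolyvagin's theorem.

\begin{Thm}[Castella--Hsieh]\label{ES}
Let $\ell\nmid2(2k-1)!\,N\varphi(N)$ be split in $K$, and let $\iota:\Qal\hookrightarrow\Qal_\ell$. Let $\chi$ be a ring class character of conductor prime to $N$. If $\kappa_{\chi,\iota}\ne0$, then $\kappa_{\chi,\iota}$ spans $\Sel(K,W_{f,\iota}(k)\otimes\iota\chi)$.
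\end{Thm}

This is \cite[Theorem B]{CH} for characters of finite order; the erratum to \cite{CH} completes its proof by means of \cite{KO}. The conductor may be divisible by $\ell$, and $f$ need not be ordinary. The theorem is phrased there in terms of generalized Heegner cycles. For $\chi$ of finite order the resulting class is a nonzero multiple of $\kappa_{\chi,\iota}$, by the comparison with classical Heegner cycles in \cite[\S4.1]{BDP2}.

\begin{proof}[Proof of Theorem \ref{A}]
Each inertial character is the restriction of exactly $h$ ring class characters. The prime $\ell$ found in the proof of Theorem \ref{main} does not divide $B$. Combine Theorems \ref{main}(b) and \ref{ES}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
An algebraically trivial cycle comes, over some number field, from a divisor of degree zero on a curve $Y$. Its class is then induced by a Galois homomorphism $H^1(Y_{/\Qal},\Q_\ell(1))\to W_{f,\iota}(k)$. The Hodge--Tate weights of the two sides are $\{0,1\}$ and $\{1-k,k\}$. As $k>1$, the homomorphism is zero. Restriction to a finite extension is injective on cohomology, so $\Psi_{f,\iota}$ kills algebraically trivial cycles. The first claim now follows from Theorem \ref{A}.

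Let $E(C)=o(C^2)$ be the number of characters of conductor at most $C$ for which $y_\chi$ vanishes in the Griffiths group. Let $b(c)$ be the number of such characters with conductor dividing $c$. Then
\[
\sum_{c\le C}b(c)\le\sum_{n\le C}E(C/n)=o(C^2).
\]
We have $[H[c]:K]\ge\varphi(c)$ and $\sum_{c\le C}c/\varphi(c)\ll C$. Hence $b(c)=o([H[c]:K])$ on a set of density one. The remaining $y_\chi$ lie in distinct eigenspaces for $\Gal(H[c]/K)$, and so they are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{basic}(c), $P(f,\psi)$ is a toric period of a vector in the automorphic representation generated by $f$. By Waldspurger's theorem \cite{Wal}, its nonvanishing implies that of the central value twisted by the Hecke character attached to $\psi$. The characters $\psi$ and $\psi^{-1}$ give the same $L$-function. Apply Theorem \ref{main}(a) to $\theta$ and to $\theta^{-1}$.
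\end{proof}

\subsection{Prime conductors}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume $\ell\nmid B$. For $\chi$ of split prime conductor $\ell\le Q$, with inertial character $\theta$, put $d=\ord(\theta)$ and $i=(\ell-1)/d$. Given $\ell$ and $i$, there are at most $hQ/i$ such $\chi$. Given $i$, there are at most $Q/i$ possible primes $\ell$. So the characters with $i>Q^{1/2}$ number $O(Q^{3/2})$.

By Theorem \ref{base}, there is a $j_0\ge k$ such that every $j'>j_0$ is regular for the trivial inertial character. For such $j'$, consider the numbers $B^{j'}P(g,\psi')$ with $g\in\cF$ and $\psi'\in X(1,j')$. Let $M(j')$ be the product of their norms to $\Q$. By Proposition \ref{height}, this is a nonzero integer with $\log|M(j')|\ll j'\log j'$.

Now suppose $i\le Q^{1/2}$. Choose any $\iota_0$ above $\ell$, and define $a_0$ as in Lemma \ref{embedding}, with $\theta'=1$. By the prime number theorem for progressions modulo $B$, there is a prime $r$ with
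\[
j_0<r\ll\log Q,\qquad r\nmid\ell-1,\qquad -r\equiv a_0\pmod{\gcd(d,B)}.
\]
Take $a=-r$ and $j'=ir$. If $\ell\nmid M(ir)$, then Lemma \ref{embedding}, Theorem \ref{congruence}(b), and Theorem \ref{ES} show that $\chi$ has the required property.

For a given $i$, the number of primes dividing one of the integers $M(ir)$ with $j_0<r\ll\log Q$ is $O(i\log^3Q)$. These primes account for $O(Q\log^3Q)$ characters. Summing over $i\le Q^{1/2}$ completes the proof.
\end{proof}

\end{document}
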